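\documentclass[a4paper,12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsthm, amssymb, amsmath}
\usepackage{fullpage}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Hs}{\mathsf{H}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator*{\avg}{avg}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Mahler measure grows like a power of the dimension}
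\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An irreducible integer polynomial with an $n$-dimensional Newton polytope has Mahler measure at least $cn^c$, whatever its degree, where $c>0$ is an absolute constant. This is best possible apart from the value of $c$, and it determines the order of growth in a problem of Boyd. The bound also holds over the Eisenstein and Gaussian integers and, on average over conjugates, over the integers of every number field.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a nonzero Laurent polynomial in $r$ variables. Its \textbf{Mahler measure} is $M(F)=\exp m(F)$, where
\[
m(F)=\int_{[0,1]^r}\log\abs{F(e^{2\pi i\theta_1},\dots,e^{2\pi i\theta_r})}\,d\theta .
\]
Integer polynomials satisfy $M(F)\ge1$, and Lehmer's problem \cite{Lehmer} is to decide whether the values exceeding $1$ come arbitrarily close to $1$. The least such value known is $\tau_0=1.17628\dots$. Dobrowolski's general lower bound \cite{Dob} weakens as the degree grows. Bounds free of the degree are available for special classes, such as non-reciprocal polynomials \cite{Smyth}. For polynomials attached to Hermitian matrices, the sharp bound $\tau_0$ was proved over $\Z$ by McKee and Smyth \cite{MS}, over most imaginary quadratic rings by Taylor \cite{Taylor}, and over $\Z[i]$ and $\Z[\omega]$ by Greaves and Taylor \cite{GT}.

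Boyd \cite{Boyd} showed that several variables belong to Lehmer's problem, because their Mahler measures are limits of one-variable measures; see also Lawton \cite{Lawton}. The \textbf{dimension} of $F$ is the dimension of its Newton polytope, which is the number of variables on which $F$ really depends. Put
\[
\mu(n)=\inf\{m(F): F\text{ is an irreducible integer polynomial of dimension }n\}.
\]
Boyd asked whether $\mu(n)$ tends to infinity. Irreducibility is essential here, as $\prod(1-x_j)$ shows. Parseval's identity applied to $1+x_1+\dots+x_n$ gives $\mu(n)\le\frac12\log(n+1)$. In the other direction, Amoroso and David \cite{AD} bounded $m(F)$ below by a negative power of the logarithm of the degree. Amoroso \cite{Am} obtained a positive constant when the degree is at most doubly exponential in $n$.

In this paper we find the order of magnitude of $\mu(n)$. For a number field $K$ and a polynomial $F$ over $\cO_K$, write $m_K(F)$ for the mean of $m(\sigma F)$ over the embeddings $\sigma:K\to\C$.

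\begin{theorem}\label{thm:main}
There are absolute constants $c,C>0$ with the following property. Let $K$ be a number field, and let $F$ be a Laurent polynomial over $\cO_K$ of dimension $n$ that is irreducible over $K$. Then
\[
m_K(F)\ge c\log n-C .
\]
In particular $c\log n-C\le\mu(n)\le\frac12\log(n+1)$.
\end{theorem}

If $K$ is imaginary quadratic then $m_K(F)=m(F)$. Since $m_K$ is additive and non-negative, we obtain a statement about the matrices of \cite{GT} when their entries may carry variable factors of modulus one.

\begin{corollary}
Let $R$ be $\Z[i]$ or $\Z[\omega]$, and let $A$ be a square matrix over $R[x_1^{\pm1},\dots,x_r^{\pm1}]$ that is Hermitian on the unit torus. Put $R_A=\det((z+1/z)I-A)$. Then every irreducible factor of $R_A$ has dimension $O(M(R_A)^{1/c})$, uniformly in $r$ and in the size of $A$.
\end{corollary}

The reason behind Theorem~\ref{thm:main} is already visible in two variables: a round Newton polygon forces a large measure.

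\begin{theorem}\label{thm:polygon}
Let $F\in\cO_K[x^{\pm1},y^{\pm1}]$ be irreducible over $K$, with Newton polygon $\Delta$. Suppose that $E\subseteq\Delta-\Delta\subseteq(1+\eps)E$ for some ellipse $E$ centred at the origin. Then $m_K(F)\ge c\log(1/\eps)-C$, with absolute constants $c,C>0$.
\end{theorem}

This too has the right order. Choose such a lattice polygon with $k=O(\eps^{-1/2})$ vertices. Give one vertex the coefficient $1$ and the other vertices the coefficient $2$. The resulting polynomial is irreducible by Eisenstein's argument, and $m(F)\le\frac12\log(4k)$.

The proof runs as follows. A polytope of large dimension has a nearly elliptical planar projection, by an argument of Gromov recorded by Milman \cite{Milman}. On an irreducible curve, the arithmetic Hodge index theorem forces the zeros of $F$ counted in different directions to have nearly the same distribution. This use of a test function and its Dirichlet integral comes from the theory of equidistribution of small points \cite{SUZ,Aut,FRL}. Section~\ref{sec:reduction} carries out these two steps. Section~\ref{sec:fluct} deduces that $\log\abs F$ fluctuates little on the unit torus. Section~\ref{sec:scales} shows that, when the polygon is round, the discreteness of the zeros produces a fixed amount of fluctuation at each of about $\log(1/\eps)$ scales.

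We do not compute $c$, and we do not know whether $\mu(n)\sim\frac12\log n$. The method needs at least two variables, so Lehmer's problem itself remains open.

\section{Preliminaries}

Implied constants in $\ll$ and $O(\cdot)$ are absolute unless indicated otherwise.

\subsection{Exponential sums}

Let $\Gamma\subset\R^2$ be a lattice, and let $\T$ be the quotient of $\R^2$ on which the functions $e^{iw\cdot\theta}$, $w\in\Gamma$, are the characters. We write $d\theta$ for Haar probability measure on $\T$ and $\E$ for integration against it. The operator $\chi(D)$ multiplies the $w$th Fourier coefficient by $\chi(w)$. Consider a nonzero finite sum
\[
P(z)=\sum_{w\in\Gamma}c_we^{w\cdot z},\qquad z=X+i\theta,\quad X\in\R^2,\ \theta\in\T ,
\]
and put $h(X)=\max\{w\cdot X:c_w\ne0\}$. We call $P$ \textbf{$\eps$-round} if $\eps\le1/10$ and
\[
\bigl|h(X)-\abs X\bigr|\le\eps\abs X\qquad\text{for all }X.
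\]
From now on $P$ is $\eps$-round. Put
\[
u=\log\abs P,\qquad u_X(\theta)=u(X+i\theta),\qquad N(X)=\E u_X .
\]
Thus $N(0)$ is the logarithmic Mahler measure $m(P)$. The Ronkin function $N$ is convex and $N-h$ is bounded \cite{PR}, so $N$ has Lipschitz constant at most $1+\eps$. Since $u\le h+O_P(1)$, the map $X\mapsto u_X$ is continuous into $L^1(\T)$ and grows at most linearly.

For $X\in\R^2$, define the Poisson average in the direction $X$ by
\[
Q_Xf(\theta)=\frac1\pi\int_\R\frac{f(\theta+\tau X)}{1+\tau^2}\,d\tau .
\]
It has multiplier $e^{-\abs{X\cdot w}}$ and is a contraction on every $L^p(\T)$. For $v\ne0$, the holomorphic function $\zeta\mapsto P(i\theta+\zeta v)e^{-\zeta h(v)}$ is bounded on the right half-plane. The Poisson--Jensen inequality therefore gives, for $0\le s<s'$,
\begin{equation}\label{eq:PJ}
u_{s'v}-h(s'v)=Q_{(s'-s)v}\bigl(u_{sv}-h(sv)\bigr)-e,\qquad e\ge0 ,
\end{equation}
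where $\E e=(N-h)(sv)-(N-h)(s'v)$.

\subsection{Zeros along a direction}

Distributions on $\R^2\times\T$ are taken with respect to $dX\,d\theta$. The Laplacian $\Delta u$ in all four real variables is a positive measure, proportional to area on the curve $P=0$.

For a unit vector $v$, let $\Delta_v=(v\cdot\nabla_X)^2+(v\cdot\nabla_\theta)^2$, and put
\[
\nu_v(f)=\int_\R\E\bigl[(u\,\Delta_vf)(sv+i\theta)\bigr]\,ds .
\]
Then $\nu_v$ is a positive measure on $\{X\in\R v\}$, which counts the zeros of $P$ on the complex lines $i\theta+\C v$. Its total mass is the width $W(v)=h(v)+h(-v)$, which lies between $1.8$ and $2.2$.

Let $f_0$ be smooth on $\T$, with no nonzero frequency perpendicular to $v$, and suppose that $f(sv+i\theta)=Q_{sv}f_0(\theta)$ for all real $s$. Then
\begin{equation}\label{eq:green}
\nu_v(f)=W(v)\,\E f_0-2\,\E\bigl[u_0\,\abs{v\cdot D}f_0\bigr].
\end{equation}
Indeed, if $\varphi(s)$ is the $w$th Fourier coefficient of $u_{sv}$, then that of $\nu_v$ is the measure $\varphi''-(v\cdot w)^2\varphi$. For $v\cdot w\ne0$, its integral against $e^{-\abs s\abs{v\cdot w}}$ is $-2\abs{v\cdot w}\varphi(0)$.

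\subsection{Defect and energy}

For all but finitely many directions $v$, the maximum defining $h(v)$ is attained at a single frequency $w(v)$. Then $(N-h)(sv)$ decreases to $\log\abs{c_{w(v)}}$ as $s\to\infty$. Put
\[
\kappa(v)=m(P)-\log\abs{c_{w(v)}}\ge0 .
\]
The means of the errors $e$ in \eqref{eq:PJ} over disjoint intervals $[s,s']$ add up to at most $\kappa(v)$. The \textbf{defect} $\kappa(P)$ is the mean of $\kappa(v)$ over the unit circle.

For a real Lipschitz function $f$ on $\R^2\times\T$, let $\abs{\nabla f}$ denote its pointwise Lipschitz constant. Given independent unit vectors $v,v'$, put
\[
\cA(f)=\int\abs{\nabla f}^2\,\Delta u,\qquad
B(f)=\frac{\nu_v(f)}{W(v)}-\frac{\nu_{v'}(f)}{W(v')},\qquad
\cE(v,v')=\sup_f\bigl(2B(f)-\cA(f)\bigr),
\]
where the supremum is over compactly supported $f$. If it is finite, scaling $f$ gives
\begin{equation}\label{eq:dual}
B(f)^2\le\cE(v,v')\,\cA(f).
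\end{equation}
By truncation, \eqref{eq:dual} also holds when $f$ and $\nabla f$ decay exponentially in $X$.

For $1\le j\le12$, choose unit vectors $v_j$ and $v_j'$ whose arguments are within $1^\circ$ of $15j^\circ$ and $(15j+60)^\circ$ respectively. We take each of them perpendicular to some nonzero vector of $\Gamma$. The \textbf{energy} of $P$ is $\cE(P)=\sum_j\cE(v_j,v_j')$.

The following statement involves no arithmetic. It is proved in Sections~\ref{sec:fluct} and~\ref{sec:scales}.

\begin{theorem}\label{thm:analytic}
If $P$ is $\eps$-round, then $\log(1/\eps)\ll1+\kappa(P)+\cE(P)$.
\end{theorem}

\section{Reduction to exponential sums}\label{sec:reduction}

In this section we deduce Theorems~\ref{thm:main} and~\ref{thm:polygon} from Theorem~\ref{thm:analytic}. The \textbf{width function} $W_F(X)$ of a Laurent polynomial $F$ is the difference between the largest and smallest values of $k\cdot X$, as $k$ runs over its exponents.

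\subsection{The Hodge index theorem}

We use the theorem of Faltings \cite{Fal} and Hriljac \cite{Hri}, in the form given by Bost \cite[\S5]{Bost} for metrics that need not be smooth.

\begin{theorem}[Hodge index]\label{thm:hodge}
Let $\mathcal M$ be a Hermitian $\Q$-line bundle on an integral normal projective arithmetic surface, with a Lipschitz metric invariant under complex conjugation. If $\mathcal M$ has degree zero on the generic fibre, then $\mathcal M^2\le0$.
\end{theorem}

Multiplying the metric by $e^{-f}$ adds $2\int f\,c_1(\mathcal M)-\frac1{2\pi}\int\abs{\nabla f}^2$ to $\mathcal M^2$, where the integrals are over the complex points of the generic fibre.

Call a two-variable polynomial $G$ \textbf{balanced} if it has dimension $2$ and the width function of each of its absolutely irreducible factors is a constant multiple of $W_G$.

\begin{proposition}\label{pro:hodge}
Let $L$ be a number field and let $G\in\cO_L[x^{\pm1},y^{\pm1}]$ be balanced. Let $\iota\in\mathrm{GL}_2(\R)$, and suppose that the sums $P_\sigma(z)=(\sigma G)(\exp\iota z)$ are $\eps$-round. Then
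\[
\avg_\sigma\kappa(P_\sigma)\le m_L(G),\qquad \avg_\sigma\cE(P_\sigma)\le12\,m_L(G).
\]
Consequently $\log(1/\eps)\ll1+m_L(G)$.
\end{proposition}

\begin{proof}
A vertex coefficient $c$ of $G$ is a nonzero algebraic integer, so $\avg_\sigma\log\abs{\sigma c}\ge0$. This gives the first inequality.

For the second, we may enlarge $L$ so that it is totally imaginary. Fix one of the pairs $v,v'$. Enlarge $\Gamma$ to a lattice with a basis $a,a'$ such that $a\perp v$ and $a'\perp v'$, and take $x=e^{a\cdot z}$ and $y=e^{a'\cdot z}$ as new coordinates. This composes $G$ with an isogeny. It preserves the Mahler measures and does not decrease $\cE(v,v')$. It also preserves the balanced condition, since the components of the preimage of an irreducible curve are translates of one another. Multiplying by a monomial, we regard $G$ as a polynomial divisible by neither $x$ nor $y$, of degrees $d_x$ and $d_y$.

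Let $\mathcal L_x,\mathcal L_y$ be the two pull-backs of $\cO(1)$ to $\mathbb P^1\times\mathbb P^1$ over $\cO_L$, with the canonical metrics defined by $\log\max(1,\abs x)$ and $\log\max(1,\abs y)$. On the divisor of $G$, we have
\[
\mathcal L_x^2=\mathcal L_y^2=0,\qquad \mathcal L_x\cdot\mathcal L_y=\sum_\sigma m(\sigma G);
\]
see \cite{Mai}. Vertical components contribute non-negatively to the last number and nothing to the first two.

Put $\mathcal M=\mathcal L_x/d_y-\mathcal L_y/d_x$. Since $G$ is balanced, $\mathcal M$ has degree zero on the generic fibre of \emph{each} horizontal component. On the curve $\sigma G=0$, counted with multiplicity, the curvature of $\mathcal L_x/d_y$ is the normalized pull-back by $x$ of Haar measure on the unit circle, which is $\nu_v/W(v)$. Likewise that of $\mathcal L_y/d_x$ is $\nu_{v'}/W(v')$.

Choose compactly supported Lipschitz functions $f_\sigma$ with $f_{\bar\sigma}(z)=f_\sigma(\bar z)$. Apply Theorem~\ref{thm:hodge} to the normalization of each horizontal component, and add with multiplicities. We obtain
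\begin{equation}\label{eq:hodge}
\sum_\sigma\Bigl(2B_\sigma(f_\sigma)-\frac1{2\pi}\int_{\sigma G=0}\abs{\nabla f_\sigma}^2\Bigr)\le\frac2{d_xd_y}\sum_\sigma m(\sigma G).
\end{equation}

Let $\gamma=\abs{\det(a,a')}$. The Lebesgue area of $\T$ is $4\pi^2/\gamma$, and with respect to Lebesgue measure $\Delta u$ is $2\pi$ times area on the curve. Hence the Dirichlet term in \eqref{eq:hodge} is at most $\cA_\sigma(f_\sigma)/\gamma$. Also $W(v)=d_y\gamma/\abs a$ and $W(v')=d_x\gamma/\abs{a'}$, so that $\gamma d_xd_y\ge W(v)W(v')>2$. Replacing $f_\sigma$ by $\gamma f_\sigma$ in \eqref{eq:hodge} therefore gives
\[
\sum_\sigma\bigl(2B_\sigma(f_\sigma)-\cA_\sigma(f_\sigma)\bigr)\le\sum_\sigma m(\sigma G).
\]
Conjugate embeddings contribute equally, so we may take the supremum over each $f_\sigma$. Summing over the twelve pairs proves the second inequality. The last assertion follows by averaging Theorem~\ref{thm:analytic} over $\sigma$.
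\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:polygon}]
We may suppose that $\eps\le1/10$. The absolutely irreducible factors of $F$ are conjugate, so they have the same width function. Hence $G=F(x,y)F(x^{-1},y^{-1})$ is balanced. It has Newton polygon $\Delta-\Delta$, and $m_K(G)=2m_K(F)$. Apply Proposition~\ref{pro:hodge}, choosing $\iota$ so that $E$ becomes the unit disc.
\end{proof}

\subsection{Round projections}

The next lemma is Gromov's version of Dvoretzky's theorem for planes \cite{Milman}. We include the short proof.

\begin{lemma}\label{lem:gromov}
For every norm on $\R^n$, $n\ge4$, there is a linear map $\iota:\R^2\to\R^n$ such that $\bigl|\norm{\iota X}-\abs X\bigr|\le\abs X/(n-2)$ for all $X$.
\end{lemma}

\begin{proof}
Put $k=\lfloor n/2\rfloor$ and embed $\C^k$ in $\R^n$. For $\zeta\in S^{2k-1}$, write
\[
f(\psi)=\norm{e^{i\psi}\zeta}=\sum_{j\in\Z}a_j(\zeta)e^{2ij\psi}.
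\]
Then $a_j(e^{i\varphi}\zeta)=e^{2ij\varphi}a_j(\zeta)$. Suppose that $a_1,\dots,a_{k-1}$ had no common zero. They would define a map $S^{2k-1}\to S^{2k-3}$, equivariant for free actions of $\Z/p\Z$ for any prime $p>2k$. This contradicts the Borsuk--Ulam theorem \cite{Dold}.

Take a common zero. Convexity gives $f+f''\ge0$, so $\abs{a_j}\le a_0/(4j^2-1)$ for $j\ne0$. Therefore
\[
\abs{f-a_0}\le a_0\sum_{j\ge k}\frac2{4j^2-1}=\frac{a_0}{2k-1}.
\]
Now take $\iota(X)=(X_1+iX_2)\zeta/a_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may suppose that $n\ge20$ and, after a monomial change of variables, that $F$ has exactly $n$ variables. Then $W_F$ is a norm on $\R^n$. Perturbing the map of Lemma~\ref{lem:gromov}, we find $\iota$ with rational entries such that
\[
\bigl|W_F(\iota X)-\abs X\bigr|\le 2\abs X/n .
\]
After a further change of variables in $\mathrm{GL}_n(\Z)$, the image of $\iota$ is the plane of the first two coordinates. Write $F=F(x,y,\mathbf t)$, and let $\Delta$ be its Newton polygon in $x,y$.

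By Gauss's lemma, $F$ is irreducible over $K(\mathbf t)$. Over the algebraic closure it is a product of conjugate absolutely irreducible factors, whose Newton polygons agree up to translation. By the Bertini--Noether theorem, there is a nonempty Zariski open set of values $\tau$ of $\mathbf t$ at which these factors remain absolutely irreducible and keep their polygons.

Take $\tau=(\zeta,\zeta^a,\dots,\zeta^{a^{n-3}})$, where $\zeta$ is a root of unity of prime order $p$, the integer $a$ is large, and $p$ is large in terms of $a$ and $F$. Then $L=K(\zeta)$ has degree $p-1$ over $K$, and $\tau$ lies in our open set. The polynomial
\[
G=F(x,y,\tau)\,F(x^{-1},y^{-1},\tau)\in\cO_L[x^{\pm1},y^{\pm1}]
\]
is balanced and has Newton polygon $\Delta-\Delta$. Proposition~\ref{pro:hodge} with $\eps=2/n$ gives $\log n\ll1+m_L(G)$.

Let $a$ and $p$ tend to infinity. The conjugates of $\tau$ over $K$ become equidistributed in the unit torus, by Weyl's criterion. For each embedding $\sigma$ of $K$, the function $\mathbf t\mapsto m(\sigma F(\cdot,\cdot,\mathbf t))$ is upper semicontinuous on that torus and has mean $m(\sigma F)$. Hence $\limsup m_L(G)\le2m_K(F)$, and the theorem follows.
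\end{proof}

\section{Fluctuations on the torus}\label{sec:fluct}

Write $\cE=\cE(P)$, which we may assume to be finite. The aim of this section is the following decomposition.

\begin{proposition}\label{pro:decomp}
There are real functions $g,b$ on $\T$ such that
\[
u_0=g+b,\qquad \sum_w\abs w\,\abs{\hat g(w)}^2\ll\cE,\qquad \E\abs b\ll\cE .
\]
\end{proposition}

\subsection{The density of zeros}

Let $\Pi_t=e^{-t\abs D}$. This is convolution over $\R^2$ with the kernel $p_t(\theta)=\frac t{2\pi}(t^2+\abs\theta^2)^{-3/2}$, which satisfies
\begin{equation}\label{eq:harnack}
p_{t'}\le\max\bigl(t'/t,\,(t/t')^2\bigr)\,p_t,\qquad \abs{\nabla p_t}\ll p_t/t,\qquad \abs{\nabla^2p_t}\ll p_t/t^2 .
\end{equation}
We also use the following standard fact. If a multiplier is supported in $\abs w\le2/\lambda$, and its derivatives of each order $k\le3$ are $O(\lambda^k)$, then its kernel is $O(p_\lambda)$.

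Let $\overline W$ be the mean of $W(v)$ over the unit circle, put $c_0=4/(\pi\overline W)$, and define the \textbf{density} at scale $t$ by
\[
\rho_t=1+c_0\,\partial_t\Pi_tu_0 .
\]
The mean of $\abs{v\cdot w}$ over $v$ is $2\abs w/\pi$. So \eqref{eq:green} gives, for continuous $\Phi$ on $\T$,
\begin{equation}\label{eq:rho}
\avg_v\nu_v\bigl(Q_X\Pi_t\Phi\bigr)=\overline W\,\E[\Phi\rho_t].
\end{equation}
Thus $\rho_t(\theta)$ is a positive harmonic function of $(\theta,t)$, with $\E\rho_t=1$ and $\Pi_{t'}\rho_t=\rho_{t+t'}$. Writing $\rho_t=\Pi_{t-\delta}\rho_\delta$ and letting $\delta\to0$, we see that $\rho_t$ also satisfies the first inequality of \eqref{eq:harnack}.

The density controls the area of the curve near the torus.

\begin{lemma}\label{lem:area}
Let $\Phi\ge0$ be continuous on $\T$, let $c>0$, and let $0<s\le\lambda$. Then
\[
\int e^{-c\abs X/\lambda}\,\Pi_\lambda\Phi\;\Delta u\ll_c\lambda\,\E[\Phi\rho_\lambda],\qquad
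\int_{\abs X\le s}\Pi_\lambda\Phi\;\Delta u\ll s\,\E[\Phi\rho_\lambda].
\]
\end{lemma}

\begin{proof}
Write $\Hs f=4(\partial^2f/\partial z_j\partial\bar z_k)$. For Hermitian $2\times2$ matrices, put
\[
\langle S,S'\rangle=S_{11}S'_{22}+S_{22}S'_{11}-S_{12}S'_{21}-S_{21}S'_{12}.
\]
This is non-negative when $S,S'\ge0$. We have $\Hs u\ge0$ and $\langle I,\Hs u\rangle=\Delta u$. By Stokes' theorem, $\int f_1\langle\Hs f_2,\Hs f_3\rangle$ is symmetric in the three functions, provided that one of them decays exponentially with its derivatives.

Put $\Omega=\Pi_t\Phi$ with $t=C_1\lambda$, where $C_1$ is a large absolute constant. For $0<\delta\le\lambda$, put $r_\delta=(\abs X^2+\delta^2)^{1/2}$ and $\varphi=e^{-r_\delta/\lambda}\Omega$. We have $\nabla r_\delta\nabla r_\delta^{\top}=I-r_\delta\nabla^2r_\delta$. By \eqref{eq:harnack}, the terms of $\Hs\varphi$ in which $\Omega$ is differentiated are $O(\varphi/(C_1\lambda^2))$. Hence
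\[
\lambda^2\,\Hs\varphi\ge\varphi\,\bigl(\tfrac12I-(\lambda+r_\delta)\nabla^2r_\delta\bigr).
\]
Put $\psi=\lambda e^{-r_\lambda/(2\lambda)}\Omega$, so that $(\lambda+r_\delta)\varphi\ll\psi$. Since $\int\langle\Hs\varphi,\Hs u\rangle=0$, we obtain
\[
\int\varphi\,\Delta u\ll\int\psi\,\langle\nabla^2r_\delta,\Hs u\rangle=\int u\,\langle\nabla^2r_\delta,\Hs\psi\rangle .
\]

Now $\abs{\nabla^2r_\delta}\ll1/\abs X$, and $\langle\nabla^2r_\delta,\Hs\psi\rangle\to\abs X^{-1}\Delta_v\psi$ as $\delta\to0$, where $v=X/\abs X$. By dominated convergence and polar coordinates, the last integral tends to $\pi\avg_v\nu_v(\psi)$. Moreover $Q_X\Omega\ge\frac12e^{-\abs X/(2\lambda)}\Omega$ by \eqref{eq:harnack}, so $\psi\ll\lambda Q_X\Omega$. Therefore \eqref{eq:rho} gives
\[
\int e^{-\abs X/\lambda}\,\Pi_t\Phi\;\Delta u\ll\lambda\,\E[\Phi\rho_t].
\]
The first assertion follows on replacing $\lambda$ by $\lambda/c$ and using \eqref{eq:harnack}.

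For the second, apply the first with $s$ in place of $\lambda$ and $\Pi_\lambda\Phi$ in place of $\Phi$. Then use $\Pi_{\lambda+s}\Phi\gg\Pi_\lambda\Phi$ and $\rho_{\lambda+s}\ll\rho_\lambda$.
\end{proof}

\subsection{A square function estimate}

In the rest of this section, $\lambda$ runs over the integer powers of $2$. Fix smooth, real, even functions $\chi_1,\dots,\chi_{12}$ such that $\sum_{\lambda,j}\chi_j(\lambda w)^2=1$ for $w\ne0$. We take $\chi_j$ supported where $1/2\le\abs w\le2$ and $\pm w$ has argument within $9^\circ$ of $15j^\circ$. Put
\[
u_{\lambda,j}=\chi_j(\lambda D)u_0,\qquad V_{\lambda,j}=\lambda^{-1}\,\E\bigl[u_{\lambda,j}^2/\rho_\lambda\bigr].
\]

\begin{lemma}\label{lem:square}
We have $\sum_{\lambda,j}V_{\lambda,j}\ll\cE$.
\end{lemma}

\begin{proof}
Fix $j$, and write $v=v_j$ and $v'=v_j'$. On the support of $\chi_j$ we have $\abs{v\cdot w}\ge0.98\abs w$ and $0.34\abs w\le\abs{v'\cdot w}\le0.65\abs w$. Hence the function
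\[
q(w)=\frac{\abs{v\cdot w}}{W(v)}-\frac{\abs{v'\cdot w}}{W(v')}
\]
is locally linear there, and $q(w)\ge0.08\abs w$.

Restrict $\lambda$ to any finite set, and put $\Phi_\lambda=u_{\lambda,j}/(\lambda\rho_\lambda)$ and $S=\sum_\lambda V_{\lambda,j}$. Define
\[
f(\alpha v+\alpha'v'+i\theta)=\sum_\lambda Q_{\alpha v}Q_{\alpha'v'}\,\frac{\chi_j(\lambda D)}{q(D)}\,\Phi_\lambda(\theta).
\]
This is a trigonometric polynomial in $\theta$, whose coefficients are Lipschitz and decay exponentially in $X$. Applying \eqref{eq:green} to $v$ and to $v'$ gives
\[
B(f)=-2\sum_\lambda\E[u_{\lambda,j}\Phi_\lambda]=-2S .
\]

Differentiating $f$ in any variable cancels the factor $1/\abs w$ that comes from $1/q$. So the standard kernel bound gives, for an absolute $c>0$,
\[
\abs{\nabla f}\ll\sum_\lambda e^{-c\abs X/\lambda}\,\Pi_\lambda\abs{\Phi_\lambda}.
\]
Since $\sum_\lambda(\abs X/\lambda)^{1/2}e^{-c\abs X/\lambda}\ll1$, the Cauchy--Schwarz inequality yields
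\[
\abs{\nabla f}^2\ll\sum_\lambda(\lambda/\abs X)^{1/2}e^{-c\abs X/\lambda}\,\Pi_\lambda(\Phi_\lambda^2)\qquad(X\ne0).
\]
Integrate this against $\Delta u$. Use the first part of Lemma~\ref{lem:area} for $\abs X>\lambda$, and the second on the dyadic shells inside $\abs X\le\lambda$. The second part also shows that $\{X=0\}$ has no mass. We find that
\[
\cA(f)\ll\sum_\lambda\lambda\,\E[\Phi_\lambda^2\rho_\lambda]=S .
\]
Now \eqref{eq:dual} gives $S\ll\cE(v,v')$.
\end{proof}

\subsection{Entropy}

\begin{proof}[Proof of Proposition~\ref{pro:decomp}]
Let $\nabla\rho_t$ be the gradient in $(\theta,t)$. We begin by bounding it in terms of the functions $u_{\lambda,j}$. The partition of unity and the kernel bound give
\[
\abs{\nabla\rho_t}\ll\sum_{\lambda,j}\lambda^{-2}e^{-t/(4\lambda)}\,\Pi_\lambda\abs{u_{\lambda,j}} .
\]
By the Cauchy--Schwarz inequality and \eqref{eq:harnack},
\[
\bigl(\Pi_\lambda\abs{u_{\lambda,j}}\bigr)^2\le\rho_{2\lambda}\,\Pi_\lambda\bigl(u_{\lambda,j}^2/\rho_\lambda\bigr)\ll\max\bigl(\lambda/t,(t/\lambda)^2\bigr)\,\rho_t\,\Pi_\lambda\bigl(u_{\lambda,j}^2/\rho_\lambda\bigr).
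\]
Therefore
\[
\Bigl(t^3\,\E\bigl[\abs{\nabla\rho_t}^2/\rho_t\bigr]\Bigr)^{1/2}\ll\sum_{\lambda,j}\min(t/\lambda,\lambda/t)\,V_{\lambda,j}^{1/2}.
\]
Square, integrate against $dt/t$, and apply Lemma~\ref{lem:square}. This gives
\[
\int_0^\infty t^2\,\E\bigl[\abs{\nabla\rho_t}^2/\rho_t\bigr]\,dt\ll\cE .
\]

Put $H(t)=\E[\rho_t\log\rho_t-\rho_t+1]$. Since $\rho$ is harmonic, $H''(t)=\E[\abs{\nabla\rho_t}^2/\rho_t]$. Also $H$ and $H'$ tend to zero at infinity. Hence
\[
\int_0^\infty H(t)\,dt=\frac12\int_0^\infty t^2H''(t)\,dt\ll\cE .
\]
Write $\rho_t-1=g_t+b_t$, where $g_t$ is supported on $\{\rho_t\le2\}$ and $b_t$ on its complement. Then $\E g_t^2+\E\abs{b_t}\ll H(t)$. Define
\[
b=-\frac2{c_0}\int_0^\infty\Pi_tb_t\,dt,\qquad g=u_0-b ,
\]
so that $\E\abs b\ll\cE$. For $w\ne0$ we have $\hat\rho_t(w)=-c_0\abs we^{-t\abs w}\hat u_0(w)$, and it follows that
\[
\hat g(w)=-\frac2{c_0}\int_0^\infty e^{-t\abs w}\hat g_t(w)\,dt .
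\]
Thus $\abs w\abs{\hat g(w)}^2\ll\int_0^\infty\abs{\hat g_t(w)}^2dt$. Summing over $w$ completes the proof.
\end{proof}

\section{Counting scales}\label{sec:scales}

We now follow $u$ outwards along the rays $X=sv_t$, where $v_t=(1,t)$ and $t\in I=[-2,2]$. At each depth $s$ we deal with functions on $I\times\T$. Their norms $\norm\cdot_p$ are taken with respect to $dt\,d\theta$.

\subsection{Transversal discs}

Let $s\ge64$. The \textbf{disc} of depth $s$ with centre $(t,\theta)$ is the map
\[
\zeta=\xi+i\tau\longmapsto\bigl(t+\xi/\sqrt s,\ \theta+(0,\tau\sqrt s)\bigr),\qquad\abs\zeta\le1 .
\]
Under $(t,\theta)\mapsto sv_t+i\theta$, it becomes the holomorphic disc $\zeta\mapsto sv_t+i\theta+(0,\zeta\sqrt s)$. For $Z\in L^2(I\times\T)$, define the seminorm $\osc_s$ by
\[
\osc_s(Z)^2=\int_{\abs t\le7/4}\E\Bigl[\inf_\ell\int_{\abs\zeta\le1}\abs{Z-\ell}^2\,d\xi\,d\tau\Bigr]\,dt .
\]
Here $Z$ is restricted to the disc with centre $(t,\theta)$, and $\ell$ runs over the affine functions of $\xi,\tau$.

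The next two lemmas show that Poisson averages are close to affine on most discs.

\begin{lemma}\label{lem:fixed}
Let $f\in L^2(\T)$, let $s/2\le d\le s$, and put $Z(t,\theta)=Q_{dv_t}f(\theta)$. Then
\[
\osc_s(Z)^2\ll\sum_{w\ne0}\abs{\hat f(w)}^2\,\abs w\min(y_w,y_w^{-2}),\qquad y_w=\sqrt s\,\abs w .
\]
In particular $\osc_s(Z)^2\ll s^{-1/2}\,\E\abs f^2$.
\end{lemma}

\begin{proof}
By Parseval's identity it suffices to treat $f=e^{iw\cdot\theta}$ with $w\ne0$. Write $y=y_w$ and $p=d(w_1+tw_2)$. Then
\begin{equation}\label{eq:slope}
\int_Ie^{-\abs p}\,dt\ll\frac1{s\abs w}=\frac{\abs w}{y^2},\qquad
\operatorname{meas}\{t\in I:\abs p\le y\}\ll\frac{\abs w}y .
\end{equation}
This is clear if $\abs{w_2}\ge\abs w/5$. Otherwise $\abs p\ge s\abs w/4>y$ throughout $I$, and it is again clear.

If $y>1$, take $\ell=0$ and use the first estimate. If $y\le1$, then on the disc $Z$ equals $e^{iw\cdot\theta}e^{-\abs{p+\alpha\xi}}e^{i\alpha'\tau}$, with $\abs\alpha,\abs{\alpha'}\le y$. Take $\ell$ to be its linear Taylor polynomial at the centre. The error is $O(y^2e^{-\abs p})$ when $\abs p>y$, and $O(y)$ when $\abs p\le y$. By \eqref{eq:slope}, the square of the error has integral $O(y\abs w)$.
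\end{proof}

Given $\Lambda\ge1$, call a real function $c$ on $I\times\T$ \textbf{tame at depth $s$} if $\abs c\le1$ and $c$ is Lipschitz in $t$ with constant $\Lambda\sqrt s$.

\begin{lemma}\label{lem:tame}
Let $c$ be tame at depth $s'$, where $1\le s'\le s/2$, and put $Z(t,\cdot)=Q_{(s-s')v_t}c(t,\cdot)$. Then $\osc_s(Z)\ll\Lambda(s'/s)^{1/8}$.
\end{lemma}

\begin{proof}
Put $\delta=s^{-1/2}(s/s')^{1/4}$, so that $s^{-1/2}\le\delta\le1$. Cut $[-7/4,7/4]$ into $O(1/\delta)$ intervals of length at most $\delta$, and choose a point $t_i$ in each. On the discs centred over the $i$th interval, $Z$ differs from $Q_{(s-s')v_t}c(t_i,\cdot)$ by $O(\Lambda\delta\sqrt{s'})$. Lemma~\ref{lem:fixed} applies to each of the latter functions, so
\[
\osc_s(Z)^2\ll\delta^{-1}s^{-1/2}+\Lambda^2\delta^2s'\ll\Lambda^2(s'/s)^{1/4}.\qedhere
\]
\end{proof}

\subsection{A single scale}

Roundness and the discreteness of the zeros enter here. On a small disc without zeros $u$ is harmonic, whereas $\abs X$ has a positive Laplacian. So $u-h$ cannot be close to an affine function.

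\begin{proposition}\label{pro:scale}
There are absolute constants $\beta,\eta>0$ and $\Lambda\ge1$ with the following property. Let $s\ge64$, let $Z\in L^2(I\times\T)$ be real, and put
\[
R(t,\theta)=u(sv_t+i\theta)-h(sv_t)-Z(t,\theta).
\]
Suppose that $\eps s\le\beta$, that $\osc_s(Z)\le\beta$, and that $\norm R_1\le s$. Then there is a function $c$, tame at depth $s$, such that $\norm{R-c}_1\le\norm R_1-\eta$.
\end{proposition}

\begin{proof}
Let $\beta\le1$ be small, to be chosen below. Write $\nabla_*$ and $\Delta_*$ for the gradient and Laplacian in the disc variable $\zeta$, so that $\Delta_*=s^{-1}\partial_t^2+s\,\partial_{\theta_2}^2$.

Let $\widetilde Z$ be the average of $Z$ over each disc against a fixed smooth radial probability density supported in $\abs\zeta<1/2$. This averaging preserves affine functions. Hence, for $\abs\zeta<1/2$, both $\widetilde Z-\ell$ and $\Delta_*\widetilde Z$ are bounded by a constant times the $L^2$ norm of $Z-\ell$ on the disc. Integrating over the centres gives
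\begin{equation}\label{eq:moll}
\int_{\abs t\le3/2}\E\bigl[\abs{Z-\widetilde Z}^2+\abs{\Delta_*\widetilde Z}^2\bigr]\,dt\ll\beta^2 .
\end{equation}
Put $U=u(sv_t+i\theta)-s\abs{v_t}-\widetilde Z$. By roundness and \eqref{eq:moll},
\begin{equation}\label{eq:UR}
\int_{\abs t\le3/2}\E\abs{U-R}\,dt\ll\beta .
\end{equation}
Moreover
\begin{equation}\label{eq:lap}
\Delta_*U=\nu-(1+t^2)^{-3/2}-\Delta_*\widetilde Z ,
\end{equation}
where $\nu=\Delta_*u$ restricts on almost every disc to $2\pi$ times the counting measure of the zeros of $P$. The mass of $\nu$ on $I\times\T$ is $\int_{\abs y\le2s}\partial_y^2N(s,y)\,dy$. This is $O(1)$, because $N$ is convex and has Lipschitz constant at most $1+\eps$.

Define $Y=\max(-1,\min(U,1))$. On almost every disc $U$ is smooth away from the zeros of $P$, where it tends to $-\infty$. So $Y$ is Lipschitz on that disc.

\begin{claim}\label{clm:dirichlet}
We have $\int_{\abs t\le5/4}\E\abs{\nabla_*Y}^2\,dt\ll1$.
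\end{claim}

Let $\Psi(x)=\int_0^x\max(-1,\min(x',1))\,dx'$, so that $0\le\Psi(x)\le\abs x$ and
\[
\Delta_*\Psi(U)=\abs{\nabla_*Y}^2+Y\Delta_*U .
\]
Integrate this against a fixed smooth cut-off in $t$ that is supported in $\abs t\le3/2$ and equals $1$ on $\abs t\le5/4$. The left side contributes $O((\norm R_1+1)/s)=O(1)$ by \eqref{eq:UR}. The last term contributes $O(1)$ by \eqref{eq:moll} and \eqref{eq:lap}. This proves Claim~\ref{clm:dirichlet}.

\begin{claim}\label{clm:large}
There is an absolute constant $\eta>0$ such that, if $\beta$ is small enough, then $J=\int_{\abs t\le1}\E\abs Y\,dt$ is at least $2\eta$.
\end{claim}

Consider the centres with $\abs t\le1/2$, which form a set of measure $1$. The mean number of zeros of $P$ in $\abs\zeta\le r$ is $O(r^2)$. So we can fix an absolute $r\in(0,1)$ such that at least half of these centres have no zero in $\abs\zeta\le r$. For such a centre, Green's formula and \eqref{eq:lap} give
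\begin{equation}\label{eq:meanvalue}
U(0)-\avg_{\abs\zeta=r}U\ge\frac{r^2}{12}-\frac1{2\pi}\int_{\abs\zeta\le r}\log\frac r{\abs\zeta}\;\abs{\Delta_*\widetilde Z}\,d\xi\,d\tau ,
\end{equation}
since $(1+t^2)^{-3/2}>1/3$ for $\abs t\le1$.

The last term of \eqref{eq:meanvalue} has mean $O(\beta)$ over the centres, and $\abs{Y(0)}$ has mean at most $J$. Also
\[
\sup_{\abs\zeta=r}Y^2\ll\avg_{\abs\zeta=r}\bigl(Y^2+\abs Y\abs{\nabla_*Y}\bigr),
\]
and this has mean $O(J+J^{1/2})$ by Claim~\ref{clm:dirichlet}.

Suppose that $\beta$ and $J$ are both small enough. By Markov's inequality there is then a centre with no zero in $\abs\zeta\le r$ for which the last term of \eqref{eq:meanvalue}, $\abs{Y(0)}$ and $\sup_{\abs\zeta=r}\abs Y$ are all less than $r^2/40$. For this centre $U=Y$ at $\zeta=0$ and on the circle. This contradicts \eqref{eq:meanvalue} and proves Claim~\ref{clm:large}.

\medskip
It remains to construct $c$. For $0<\delta\le1$, let $Y_\delta$ be the mean of $Y$ in the variable $t$ over $[t-\delta/\sqrt s,t+\delta/\sqrt s]$. Let $\chi(t)$ be a fixed smooth cut-off that is supported in $\abs t\le9/8$ and equals $1$ on $\abs t\le1$. Put $c=\chi Y_\delta$. This is tame at depth $s$, with $\Lambda=1/\delta+O(1)$, and Claim~\ref{clm:dirichlet} gives $\norm{c-\chi Y}_1\ll\delta$. Since $\abs{U-\chi Y}=\abs U-\chi\abs Y$, it follows from \eqref{eq:UR} that
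\[
\norm{R-c}_1\le\norm R_1-J+O(\beta+\delta).
\]
By Claim~\ref{clm:large}, sufficiently small absolute values of $\beta$ and $\delta$ finish the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:analytic}}

Take $g$ and $b$ from Proposition~\ref{pro:decomp}, and $\beta,\eta,\Lambda$ from Proposition~\ref{pro:scale}. Put
\[
M_0=4\,\E\abs b+\int_I\kappa(v_t)\,dt\ll\cE(P)+\kappa(P).
\]
For $k\ge6$, let $s_k=2^k$. We define functions $Z_k$, $R_k$ and $c_k$ on $I\times\T$ recursively. Put
\begin{align*}
Z_k(t,\cdot)&=Q_{s_kv_t}g+\sum_{6\le j<k}Q_{(s_k-s_j)v_t}c_j(t,\cdot),\\
R_k(t,\cdot)&=u_{s_kv_t}-h(s_kv_t)-Z_k(t,\cdot).
\end{align*}
Call $k$ \textbf{active} if $s_k$ and $Z_k$ satisfy the hypotheses of Proposition~\ref{pro:scale}, and in that case let $c_k$ be the function it provides. Otherwise put $c_k=0$.

By \eqref{eq:PJ}, we have
\[
R_6=Q_{s_6v_t}b-e_5,\qquad R_{k+1}=Q_{(s_{k+1}-s_k)v_t}(R_k-c_k)-e_k ,
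\]
where $e_k\ge0$ and $\sum_k\norm{e_k}_1\le\int_I\kappa(v_t)\,dt$. The operators $Q_X$ are contractions on $L^1$, and each active index lowers the norm by at least $\eta$. Hence $\norm{R_k}_1\le M_0$ for all $k$, and \emph{there are at most $M_0/\eta$ active indices}.

By Lemma~\ref{lem:fixed},
\[
\sum_k\osc_{s_k}(Q_{s_kv_t}g)^2\ll\sum_w\abs w\abs{\hat g(w)}^2\ll\cE(P).
\]
So only $O(\cE(P))$ indices $k$ satisfy $\osc_{s_k}(Q_{s_kv_t}g)>\beta/2$. Call these \textbf{rough}.

By Lemma~\ref{lem:tame}, there is an absolute integer $j_0$ such that the terms of $Z_k$ with $j<k-j_0$ contribute at most $\beta/2$ to $\osc_{s_k}(Z_k)$ in total.

Now let $k$ satisfy
\begin{equation}\label{eq:range}
\max(64,M_0)\le2^k\le\beta/\eps .
\end{equation}
Suppose that $k$ is not rough and that none of $k-j_0,\dots,k-1$ is active. Then $\osc_{s_k}(Z_k)\le\beta$, so $k$ is active. Thus every $k$ satisfying \eqref{eq:range} is either rough or lies within $j_0$ of an active index. Counting these indices gives
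\[
\log_2(\beta/\eps)-\log_2(64+M_0)-1\le O(\cE(P))+(j_0+1)M_0/\eta .
\]
Therefore $\log(1/\eps)\ll1+\kappa(P)+\cE(P)$. This proves Theorem~\ref{thm:analytic}, and with it Theorems~\ref{thm:main} and~\ref{thm:polygon}.\qed

\end{document}
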